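\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[left=2.5cm,right=2.5cm,bottom=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=black,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cL}{\mathscr L}
\newcommand{\dd}{\mathbf d}
\newcommand{\eps}{\varepsilon}
\newcommand{\res}{\mathbin{\llcorner}}
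\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\title[Uniqueness of blow-downs and lower \L ojasiewicz inequality]{Ancient Lagrangian mean curvature flows of surfaces: lower \L ojasiewicz inequality and uniqueness of blow-downs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every ancient zero-Maslov Lagrangian mean curvature flow in $\C^2$ with bounded area ratios has a unique blow-down, and converges to it at a power rate. No condition is placed on the number, multiplicities or intersections of the limiting planes, on the topology of the surfaces, or on the oscillation of the Lagrangian angle. For arbitrary Maslov class, the same holds as soon as one blow-down is a cone. The proof rests on a one-sided \L ojasiewicz inequality with exponent $1/2$ for the Gaussian area of Lagrangian surfaces.
\end{abstract}

\maketitle
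\tableofcontents

\section{Introduction}

\subsection{The general setting: ancient Lagrangian flows}
This article concerns the behavior, as $t\to-\infty$, of ancient solutions of Lagrangian mean curvature flow. Our goal is to show that in $\C^2$ such a solution selects a single configuration of planes, and to measure how fast it approaches it.

An oriented immersed surface $L$ in $\C^2$ is \textit{Lagrangian} if multiplication by $i$ maps its tangent planes to its normal planes. Its \textit{Lagrangian angle} $\theta:L\to\R/2\pi\Z$ is defined by $dz_1\wedge dz_2|_L=e^{i\theta}\operatorname{vol}_L$, and its mean curvature vector is
\begin{align}\label{eq: H}
H=i\nabla\theta,
\end{align}
see \cite{HL}. We say that $L$ is \textit{zero-Maslov} if $\theta$ lifts to a real-valued function, and \textit{special Lagrangian} if $\theta$ is constant. Mean curvature flow preserves the Lagrangian condition \cite{Smoczyk}. Thomas and Yau \cite{TY} and Joyce \cite{Joyce} proposed to use the flow of zero-Maslov Lagrangians to produce special Lagrangians.

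Any such program has to deal with singularities. By work of Neves \cite{Neves}, the tangent flows of a zero-Maslov flow are static unions of special Lagrangian cones. The way in which a singularity forms is therefore recorded by the finer, Type II, rescalings, whose limits are \textit{ancient} flows. The basic invariant of an ancient flow $(M_t)_{t<0}$ is its \textit{blow-down}, or tangent flow at infinity: a limit of $|t_j|^{-1/2}M_{t_j}$ along a sequence $t_j\to-\infty$. Lambert, Lotay and Schulze \cite{LLS} proved the analogue of Neves' theorem for blow-downs. In $\C^2$ the limits are unions of Lagrangian planes with multiplicities. Since they are obtained by compactness, the planes could a priori depend on the sequence $t_j$.

Uniqueness is known in special cases, where it follows from a classification of the flow. Under almost calibrated and exactness assumptions, two transverse planes are treated in \cite{LLS}, and two planes with distinct angles meeting along a line are treated by Lotay, Schulze and Sz\'ekelyhidi \cite{LSSancient}. For embedded plane curves of finite entropy, uniqueness of the blow-down was proved by Choi, Seo, Su and Zhao \cite{CSSZ}.

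The companion problem at a finite singular time has been studied extensively, largely through the methods of Allard and Almgren \cite{AA} and Simon \cite{Simon}. See \cite{Schulze,CM,CS} for smooth shrinkers, \cite{OpenAI} for embedded surfaces in $\R^3$, \cite{FH} for certain minimal hypercones, and \cite{LSSneck,LiSz} for Lagrangian flows. These results concern limits of multiplicity one, over which the flow is a graph away from a small set. A general union of planes offers no such description. Nearby surfaces can have many sheets, joined by necks in uncontrolled number and position.

\subsection{Statement of the main results}
For $\Lambda\ge1$, let $\cL_\Lambda$ be the class of nonempty, smooth, oriented, properly immersed Lagrangian surfaces $L$ in $\C^2$, without boundary, whose area measure $\mu_L$ satisfies
\begin{align*}
\mu_L(B_R)\le\Lambda R^2\qquad\forall\,R>0.
\end{align*}
Here $B_R$ is the open ball centered at the origin. The \textit{Gaussian measure} of $L$ is $\nu_L:=\rho\,\mu_L$, where $\rho(x):=(4\pi)^{-1}e^{-|x|^2/4}$. We compare finite measures on $\C^2$ through
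\begin{align*}
\dd(\nu,\nu'):=\sup\Big\{\int f\,d(\nu-\nu')\ :\ f\in C^1(\C^2),\ |f|\le1,\ |Df|\le1\Big\}.
\end{align*}
Under the area bound, $\dd$-convergence of Gaussian measures is equivalent to weak convergence of the area measures.

An \textit{ancient flow in $\cL_\Lambda$} is a smooth mean curvature flow $(M_t)_{t<0}$, proper in spacetime, with $M_t\in\cL_\Lambda$ for all $t$. The area bound holds for some $\Lambda$ whenever the flow has finite entropy. We write
\begin{align*}
\tau:=-\log(-t),\qquad L_\tau:=|t|^{-1/2}M_t,\qquad\mu_\tau:=\mu_{L_\tau},\qquad\nu_\tau:=\nu_{L_\tau}.
\end{align*}
A \textit{blow-down} is a weak limit $\mu$ of $\mu_{\tau_j}$ with $\tau_j\to-\infty$. It is \textit{conical} if $\mu(\lambda A)=\lambda^2\mu(A)$ for all Borel sets $A$ and all $\lambda>0$.

\begin{theorem}[Uniqueness of blow-downs]\label{thm: main}
For every $\Lambda$ there is $\alpha=\alpha(\Lambda)>0$ with the following property. Let $(M_t)_{t<0}$ be an ancient flow in $\cL_\Lambda$ satisfying one of the following conditions:
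\begin{enumerate}[(i)]
\item the surfaces $M_t$ are zero-Maslov;
\item one blow-down of the flow is conical.
\end{enumerate}
Then the blow-down is unique, and has the form
\begin{align}\label{eq: planes}
\mu_\infty=\sum_{l=1}^Q\mathscr H^2\res P_l,
\end{align}
where $P_1,\dots,P_Q$ are Lagrangian planes through the origin, not necessarily distinct. Moreover, there is a constant $K$, depending on the flow, such that for all sufficiently negative $t$
\begin{align}\label{eq: rate}
\dd(\nu_\tau,\rho\,\mu_\infty)\le K|t|^{-\alpha},\qquad
\int_{-\infty}^\tau\int\frac{|H|^2+|x^\perp|^2}{(1+|x|^2)^2}\,d\nu_\sigma\,d\sigma\le K|t|^{-2\alpha}.
\end{align}
\end{theorem}

Let us spell out what the hypotheses allow.
\begin{itemize}
\item The planes may have any multiplicities and any Lagrangian angles, and they may meet along lines.
\item The surfaces need not be exact, embedded or connected. There is no bound on their genus or curvature.
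\item In case (i) the angle need not be bounded, and in particular the flow need not be almost calibrated.
\end{itemize}

Type II limits of a smooth flow are not known to be smooth in general. Our estimates depend only on $\Lambda$, so they pass to such limits.

\begin{corollary}[Uniqueness for limit flows]\label{cor: limits}
Let $(M^j_t)_{-T_j<t\le-1}$, with $T_j\to\infty$, be smooth, spacetime proper, zero-Maslov flows in $\cL_\Lambda$. Assume that their area measures converge weakly for every $t\le-1$. Then the limiting family of measures has a unique blow-down. It has the form \eqref{eq: planes}, and the first estimate in \eqref{eq: rate} holds.
\end{corollary}

\begin{remark}
A power rate is the best possible, and the exponent must depend on $\Lambda$; see Example \ref{ex: rate}. We do not determine the optimal value of $\alpha$. Our argument uses that the spherical slices of a surface are curves, and we make no claim in $\C^n$ for $n\ge3$.
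\end{remark}

\subsection{Lower \L ojasiewicz inequalities}
At a point, the density ratio of a minimal surface approaches its limit from above, and the epiperimetric inequality of White \cite{White} bounds the excess. At infinity the limit is approached from below, and one has to bound a deficit. Rivi\`ere \cite{Riviere} introduced the \textit{lower} epiperimetric inequality for area-minimizing surfaces to control such deficits. Edelen, Spolaor and Velichkov \cite{ESV} obtained inequalities covering both signs near cones with isolated singularity. Our main tool is a parabolic counterpart of Rivi\`ere's inequality.

For $L\in\cL_\Lambda$, set $\Phi:=H+\frac12x^\perp$ and
\begin{align*}
\cF(L):=\nu_L(\C^2),\qquad
\cG(L)^2:=\int|\Phi|^2\,d\nu_L,\qquad
\cD(L)^2:=\int\frac{|x^\perp|^2}{(1+|x|^2)^2}\,d\nu_L.
\end{align*}
Thus $\cF$ is the Gaussian area, normalized to be one on planes through the origin, and $\cG$ is the norm of its gradient. The quantity $\cD$ measures the failure of $L$ to be a cone.

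\begin{theorem}[Lower \L ojasiewicz inequality]\label{thm: loj}
For every $\Lambda$ there are $a_0\in(0,1)$ and $C_0\ge1$ such that the following holds for all $L\in\cL_\Lambda$.
\begin{enumerate}[(i)]
\item If $\cD^2+\cG^2\le a_0^2$, then there is an integer $k$ with $|\cF-k|\le C_0(\cD^2+\cG^2)\le\frac14$ and
\begin{align}\label{eq: loj}
k-\cF+C_0^{-1}\cD^2\le C_0\,\cG^2.
\end{align}
\item If $L$ is zero-Maslov, then, with no smallness assumption, $k-\cF\le C_0\,\cG^2$ for every integer $k\le\cF+\frac12$.
\end{enumerate}
\end{theorem}

\begin{remark}
The inequality is one-sided, and we do not expect a bound of the form $\cF-k\le C\cG^2$. Such a bound would give power rates at finite-time singularities. Products of a line with the cusp singularities of Angenent and Vel\'azquez \cite{AV} exhibit iterated logarithms instead.
\end{remark}

\subsection{Ideas of the proofs and structure of the article}
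We never write $L$ as a graph. The proof of Theorem \ref{thm: loj} has three steps.

First, a radial vector field with a jump across a sphere expresses $\cF$ as the flux of $L$ through that sphere, plus a \textit{positive} term comparable to $\cD^2$, up to an error $O(\cG^2)$. This is done in Section \ref{sec: prelim}.

Second, the angle is nearly constant on each closed curve of a good spherical slice. The curve is then close to a Hopf circle, for a complex structure which depends on the curve, and its flux is an integer up to a quadratic error. The use of the Hopf fibration is classical for complex curves, and related arguments appear in the study of semicalibrated cycles \cite{PR}. We also show that the angle stays near a finite set on all curves of definite flux. This is the content of Section \ref{sec: slicing}.

The quadratic error is a priori as large as $\cD^2$, and the third step is to improve on this. On a self-shrinker the angle is drift harmonic; this is the mechanism which rules out nontrivial zero-Maslov shrinkers, cf.\ \cite{Neves}. In Section \ref{sec: loj} we test the approximate equation with a small sawtooth function of the angle, cut off at a large radius $R$. The Gaussian weight gains a factor $e^{-R^2/8}$, while the weight in $\cD$ loses only a power of $R$. The error can then be absorbed by the positive term from the first step.

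Theorem \ref{thm: main} and Corollary \ref{cor: limits} are proved in Section \ref{sec: unique}, by the finite length argument of \cite{Simon}.

\section{Preliminaries on the Gaussian area}\label{sec: prelim}
Throughout, $c$ and $C$ denote positive constants depending only on $\Lambda$, and $C_R$ may also depend on $R$. We write $r:=|x|$ and omit the subscript $L$. Subsets of $\C^2$ are identified with their preimages in the immersed surface, so integrals count multiplicity. The area bound gives $\int(1+r^2)\,d\nu\le C$.

We assume $\cG<\infty$, since otherwise Theorem \ref{thm: loj} is trivial, and put
\begin{align*}
a:=(\cD^2+\cG^2)^{1/2}.
\end{align*}
Since $H=\Phi-\frac12x^\perp$, we have $\int|H|^2(1+r^2)^{-2}d\nu\le2a^2$. Hence, for $R\ge1$,
\begin{align}\label{eq: local energy}
\int_{B_R}|H|^2\,d\nu\le CR^4a^2,\qquad\int_{B_R}\big(|H|^2+|x^\perp|^2\big)\,d\mu\le C_R\,a^2.
\end{align}

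\subsection{First variation identities}
Let $Y$ be a compactly supported Lipschitz vector field along $L$. The first variation formula applied to $\rho Y$ reads
\begin{align}\label{eq: first variation}
\int\Big(\dv_LY-\frac12\langle x,Y\rangle\Big)\,d\nu=-\int\langle\Phi,Y\rangle\,d\nu.
\end{align}
By a cutoff, it also holds for bounded Lipschitz fields. For $Y=\phi(r)x$, the integrand on the left is
\begin{align}\label{eq: radial}
2\phi+r\phi'-\frac{r^2}2\phi-\frac{\phi'}r|x^\perp|^2.
\end{align}
Our first lemma controls $\cD$ by a weakly continuous quantity.

\begin{lemma}\label{lem: Z}
Let
\begin{align*}
h(x):=\frac{r^2}{2(1+r^2)}-\frac2{(1+r^2)^2},\qquad\cZ(L):=\int h\,d\nu.
\end{align*}
Then $|\cZ-2\cD^2|\le\cG\cD$, and in particular $\cD^2\le\cZ+\cG^2/4$. Moreover, $\int h\rho\,d\mu'=0$ for every conical Radon measure $\mu'$.
\end{lemma}
\begin{proof}
For $\phi=-(1+r^2)^{-1}$, the expression \eqref{eq: radial} equals $h-2|x^\perp|^2(1+r^2)^{-2}$. The first claim follows from \eqref{eq: first variation} and Cauchy--Schwarz, since $\Phi$ is normal. In particular $\cZ$ vanishes on planes through the origin. On radial functions, every conical measure agrees with a multiple of the area measure of such a plane.
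\end{proof}

For a regular value $s>0$ of $r|_L$, the slice $\Gamma_s:=L\cap\partial B_s$ is a finite union of closed curves. For a locally Lipschitz function $\zeta$ on $L\smallsetminus\{0\}$ we define the \textit{flux}
\begin{align*}
m_\zeta(s):=\frac1{2\pi s^2}\int_{\Gamma_s}\zeta\,|x^\top|,\qquad m(s):=m_1(s),
\end{align*}
where curves are integrated with respect to arclength. The divergence theorem for $\zeta x/r^2$ gives, for regular values $s<s'$,
\begin{align}\label{eq: transport}
m_\zeta(s')-m_\zeta(s)=\frac1{2\pi}\int_{B_{s'}\smallsetminus B_s}\Big(\frac{\langle\nabla\zeta,x\rangle}{r^2}+2\zeta\frac{|x^\perp|^2}{r^4}+\zeta\frac{\langle H,x^\perp\rangle}{r^2}\Big)\,d\mu.
\end{align}

\begin{lemma}[Gaussian area and flux]\label{lem: flux}
There is $c_1>0$ such that, for every regular value $s\in(1,2)$,
\begin{align*}
c_1\cD^2-C\cG^2\le\cF-m(s)\le Ca^2.
\end{align*}
\end{lemma}
\begin{proof}
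Define
\begin{align*}
\phi(r):=\frac{2(e^{r^2/4}-1)}{r^2}\quad\text{for }r<s,\qquad\phi(r):=-\frac2{r^2}\quad\text{for }r>s.
\end{align*}
Both branches solve $2\phi+r\phi'-r^2\phi/2=1$. Apply the divergence theorem to $\rho\phi x$ inside and outside $B_s$, and add the results. The boundary terms combine to
\begin{align*}
\frac{e^{-s^2/4}}{4\pi}\big(\phi(s^-)-\phi(s^+)\big)\int_{\Gamma_s}|x^\top|=m(s).
\end{align*}
Thus \eqref{eq: radial} gives
\begin{align}\label{eq: flux identity}
\cF=m(s)+\int\frac{\phi'}r|x^\perp|^2\,d\nu-\int\phi\,\langle\Phi,x^\perp\rangle\,d\nu.
\end{align}
The inner branch is a power series $\frac12+\frac{r^2}{16}+\dots$ in $r^2$ with positive coefficients. On the outer branch, $\phi'/r=4r^{-4}$. Therefore, uniformly in $s\in(1,2)$,
\begin{align*}
\frac c{(1+r^2)^2}\le\frac{\phi'}r\le\frac C{(1+r^2)^2},\qquad|\phi|\le\frac C{1+r^2}.
\end{align*}
The first integral in \eqref{eq: flux identity} is then comparable to $\cD^2$, and the second is at most $C\cG\cD$ in absolute value. Young's inequality concludes the proof.
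\end{proof}

\subsection{The Lagrangian angle}
For $\vartheta\in\R/2\pi\Z$, let
\begin{align*}
J_\vartheta(z_1,z_2):=e^{i\vartheta}(-\bar z_2,\bar z_1).
\end{align*}
This is an orthogonal complex structure on $\R^4$ which anticommutes with $i$. For a unit vector $v$, the pair $(v,J_\vartheta v)$ is the unique unitary basis with first vector $v$ and determinant $e^{i\vartheta}$. Hence the oriented Lagrangian planes with angle $\vartheta$ are exactly the $J_\vartheta$-complex lines.

\begin{lemma}[Equation for the angle]\label{lem: angle}
For every compactly supported Lipschitz function $f$ on $L$,
\begin{align}\label{eq: angle}
\int\langle\nabla f,\nabla\theta\rangle\,d\nu=\int\Big\langle\Phi,\,i\nabla f-\frac12f\,ix\Big\rangle\,d\nu.
\end{align}
\end{lemma}
\begin{proof}
Take $Y=f\,ix$ in \eqref{eq: first variation}. Since $\dv_L(ix)=0$ and $\langle x,ix\rangle=0$, we get
\begin{align*}
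\int\langle\nabla f,ix\rangle\,d\nu=-\int f\langle\Phi,ix\rangle\,d\nu.
\end{align*}
The vector $i\nabla f$ is normal, and $x^\perp=2\Phi-2i\nabla\theta$ by \eqref{eq: H}. Hence
\begin{align*}
\langle\nabla f,ix\rangle=-\langle i\nabla f,x^\perp\rangle=2\langle\nabla f,\nabla\theta\rangle-2\langle\Phi,i\nabla f\rangle,
\end{align*}
and \eqref{eq: angle} follows.
\end{proof}

\subsection{The rescaled flow}
Along a flow in $\cL_\Lambda$ we write $\cF(\tau):=\cF(L_\tau)$, and similarly for $\cG$, $\cD$, $\cZ$ and $a$. We use Huisken's monotonicity formula \cite{Huisken} in the following form.

\begin{lemma}\label{lem: flow}
For $\sigma<\tau$ we have $\cF(\sigma)-\cF(\tau)=\int_\sigma^\tau\cG^2$, and
\begin{align}\label{eq: speed}
\dd(\nu_\sigma,\nu_\tau)+|\cZ(\sigma)-\cZ(\tau)|\le C\int_\sigma^\tau(\cG+\cG^2).
\end{align}
\end{lemma}
\begin{proof}
The normal velocity of $L_\tau$ is $\Phi$. So, for $f\in C^1_c(\C^2)$,
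\begin{align*}
\frac d{d\tau}\int f\,d\nu_\tau=\int\big(\langle Df,\Phi\rangle-f|\Phi|^2\big)\,d\nu_\tau.
\end{align*}
Let $\eta_R$ be cutoffs increasing to $1$, with $|D\eta_R|\le1/R$. Taking $f=\eta_R^2$ and using $2\eta_R|D\eta_R||\Phi|\le\frac12\eta_R^2|\Phi|^2+2R^{-2}$, we find that $\int_\sigma^\tau\cG^2<\infty$. We may therefore insert $f\eta_R$ and let $R\to\infty$, for any bounded $f$ with bounded gradient. The choice $f=1$ gives the identity. Cauchy--Schwarz gives \eqref{eq: speed}, because $h$ and $Dh$ are bounded.
\end{proof}

\section{The slicing lemma and the localization of the angle}\label{sec: slicing}
In this section we study the slices $\Gamma_s$ with $s\in(1,2)$. For a measurable subset $\gamma$ of $\Gamma_s$, set
\begin{align*}
m(\gamma):=\frac1{2\pi s^2}\int_\gamma|x^\top|,\qquad q(\gamma):=\int_\gamma\big(|H|^2+|x^\perp|^2\big).
\end{align*}
The coarea formula and \eqref{eq: local energy} give $\int_1^2\operatorname{length}(\Gamma_s)\,ds\le4\Lambda$ and $\int_1^2q(\Gamma_s)\,ds\le Ca^2$. We can thus fix $C_1=C_1(\Lambda)$ so that the radii in the next definition form a set of measure at least $1/2$.

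\begin{definition}
A regular value $s\in(1,2)$ is \textit{good} if $\operatorname{length}(\Gamma_s)\le16\Lambda$ and $q(\Gamma_s)\le C_1a^2$. A component $\gamma$ of $\Gamma_s$ is \textit{essential} if $m(\gamma)\ge1/2$.
\end{definition}

An essential component has length at least $\pi$. A good slice therefore has at most $16\Lambda/\pi$ of them.

\begin{lemma}[Slicing lemma]\label{lem: slicing}
Let $s$ be good and let $\gamma$ be a component of $\Gamma_s$. Let $\vartheta$ be the value of $\theta$ at some point of $\gamma$. Then $\dist(\theta,\vartheta)\le Cq(\gamma)^{1/2}$ on $\gamma$, and
\begin{align}\label{eq: quantization}
\dist(m(\gamma),\Z)\le Cq(\gamma).
\end{align}
Moreover, $\gamma$ has a unit tangent field $T$ with
\begin{align}\label{eq: Hopf ODE}
\int_\gamma|T-s^{-1}J_\vartheta x|\le Cq(\gamma)^{1/2}.
\end{align}
\end{lemma}
\begin{proof}
Write $q=q(\gamma)$, and let $\delta\in(-\pi,\pi]$ represent $\theta-\vartheta$. Since $|\nabla\theta|=|H|$ and $\gamma$ has bounded length,
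\begin{align*}
|\delta|\le\int_\gamma|H|\le Cq^{1/2}.
\end{align*}
Let $n:=x^\top/|x^\top|$ be the conormal, and put $T:=J_\theta n$. We have $|n-x/s|\le\sqrt2\,|x^\perp|$ and $J_\vartheta=e^{-i\delta}J_\theta$. Hence $|T-s^{-1}J_\vartheta x|\le\sqrt2\,|x^\perp|+|\delta|$, which proves \eqref{eq: Hopf ODE}.

Since $J_\theta$ anticommutes with $i$ and the vector $in$ is normal to $L$,
\begin{align*}
\langle J_\vartheta x,T\rangle=|x^\top|\cos\delta-\langle x^\perp,in\rangle\sin\delta.
\end{align*}
So the one-form $\beta:=r^{-2}\langle J_\vartheta x,dx\rangle$ satisfies
\begin{align}\label{eq: flux and holonomy}
\Big|2\pi m(\gamma)-\oint_\gamma\beta\Big|\le C\int_\gamma\big(\delta^2+|x^\perp|^2\big)\le Cq.
\end{align}
Now $\beta$ is the standard connection form of the Hopf fibration $\Pi:\partial B_s\to\mathbb S^2$ defined by $J_\vartheta$. The vector $J_\vartheta x$ is vertical, so by \eqref{eq: Hopf ODE} the closed curve $\Pi\circ\gamma$ has length $\ell\le Cq^{1/2}$. We claim that
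\begin{align}\label{eq: holonomy}
\dist\Big(\oint_\gamma\beta,\,2\pi\Z\Big)\le C\ell^2.
\end{align}
This is trivial if $\ell\ge1$. Otherwise $\Pi\circ\gamma$ lies in a geodesic disc of radius one. Over this disc, $\beta=d\varphi+\Pi^*\beta_0$, where $\varphi\in\R/2\pi\Z$ is a fiber coordinate and $\beta_0$ is a one-form with universally bounded $C^1$ norm. The integral of $d\varphi$ lies in $2\pi\Z$. Subtracting from $\beta_0$ the constant coefficient form which agrees with it at one point of the curve, we see that its integral is at most $C\ell^2$ in absolute value. This proves \eqref{eq: holonomy}, and \eqref{eq: quantization} follows from \eqref{eq: flux and holonomy}.
\end{proof}

If $\gamma$ is not essential, then $m(\gamma)=\dist(m(\gamma),\Z)$. Hence, on a good slice,
\begin{align}\label{eq: inessential}
\sum_{\gamma\text{ not essential}}m(\gamma)\le Ca^2.
\end{align}

\begin{lemma}[Localization of the angle]\label{lem: localization}
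There are $a_1,C_2>0$, depending only on $\Lambda$, with the following property. If $0<a\le a_1$, then there is a set $\Theta\subset\R/2\pi\Z$ with at most $16\Lambda/\pi$ elements such that every essential component of every good slice is contained in
\begin{align*}
U:=\{p\in L:\dist(\theta(p),\Theta)<C_2a\}.
\end{align*}
\end{lemma}
\begin{proof}
Fix a good radius $s_0$. Choose one point on each essential component of $\Gamma_{s_0}$, and let $\Theta$ be the set of values of $\theta$ at these points. For $N\ge1$, let
\begin{align*}
\zeta:=\min\Big\{1,\frac{\dist(\theta,\Theta)}{Na}\Big\},
\end{align*}
with $\zeta=1$ if $\Theta$ is empty. By Lemma \ref{lem: slicing} and \eqref{eq: inessential}, $m_\zeta(s_0)\le C/N+Ca^2$. We also have $|\nabla\zeta|\le|H|/(Na)$ and $\int_{B_2}|H|\,d\mu\le Ca$. Thus \eqref{eq: transport} and \eqref{eq: local energy} give
\begin{align*}
m_\zeta(s)\le C/N+Ca^2\qquad\text{for every regular value }s\in(1,2).
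\end{align*}
Fix $N$ large and $a_1$ small so that the right-hand side is less than $1/2$. Then every essential component contains a point where $\zeta<1$, that is, where $\dist(\theta,\Theta)<Na$. If the slice is good, Lemma \ref{lem: slicing} gives $\dist(\theta,\Theta)<(N+C)a$ on the whole component.
\end{proof}

The slicing lemma also identifies the limits of almost conical surfaces. For zero-Maslov flows with bounded angle, this recovers the two-dimensional case of the structure theorems in \cite{Neves,LLS}.

\begin{lemma}\label{lem: compactness}
Let $L_j\in\cL_\Lambda$ satisfy $a(L_j)\to0$ and $\mu_{L_j}\rightharpoonup\mu_\infty$. Then $\mu_\infty$ has the form \eqref{eq: planes}, with $Q=\lim_j\cF(L_j)$.
\end{lemma}
\begin{proof}
Choose a good radius $s_j$ for $L_j$. After passing to a subsequence, $s_j\to s_*\in[1,2]$, the number of essential components is constant, and their lengths, initial points and angles $\vartheta$ converge. By \eqref{eq: Hopf ODE}, their arclength parametrizations subconverge uniformly to closed solutions of equations $\gamma'=s_*^{-1}J_\vartheta\gamma$. Each such solution covers the circle $P\cap\partial B_{s_*}$ an integer number of times, for some Lagrangian plane $P$. List these planes as $P_1,\dots,P_Q$, repeated according to the covering numbers.

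Let $f$ be smooth and $0$-homogeneous on $\C^2\smallsetminus\{0\}$. Using \eqref{eq: inessential} and $0\le r-|x^\top|\le|x^\perp|^2/r$, we obtain, for the fluxes of $L_j$,
\begin{align*}
m_f(s_j)\longrightarrow\bar f:=\sum_{l=1}^Q\frac1{2\pi}\int_{P_l\cap\partial B_1}f.
\end{align*}
Homogeneity gives $\langle\nabla f,x\rangle=-\langle Df,x^\perp\rangle$. Hence, by \eqref{eq: transport} and \eqref{eq: local energy}, $m_f(s)\to\bar f$ uniformly over regular values in compact subsets of $(0,\infty)$. For $g\in C_c((0,\infty))$, the coarea formula now yields
\begin{align*}
\int g(r)f\,d\mu_{L_j}=\int g(r)f\,\frac{|x^\top|^2}{r^2}\,d\mu_{L_j}+o(1)=\bar f\int_0^\infty2\pi s\,g(s)\,ds+o(1).
\end{align*}
This proves \eqref{eq: planes} away from the origin. The area bound excludes an atom at the origin, and it gives $\cF(L_j)\to Q$.
\end{proof}

\section{Proof of the lower \L ojasiewicz inequality}\label{sec: loj}
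By \eqref{eq: local energy}, the $L^2$ energy of $H$ in $B_2$ is at most $Ca^2$. The next lemma improves this bound on the part of $L$ where the angle lies in a short arc.

\begin{lemma}\label{lem: window}
Let $\vartheta\in\R/2\pi\Z$, $0<w\le1$ and $R\ge2$. Then
\begin{align*}
\int_{B_2\cap\{\dist(\theta,\vartheta)<w\}}|H|^2\,d\nu\le C\big(R^4wa^2+R^3e^{-R^2/8}wa+R^2a\,\cG+w\,\cG\big).
\end{align*}
\end{lemma}
\begin{proof}
Let $\psi:\R/2\pi\Z\to\R$ be the continuous function with $\psi(\vartheta+u)=u$ for $|u|\le w$ which is affine on the complementary arc. Its slope there is $-w/(\pi-w)\ge-w$. Thus $|\psi|\le w$ and $-w\le\psi'\le1$.

Let $0\le\eta\le1$ be a $1$-Lipschitz cutoff equal to one on $B_R$ and to zero outside $B_{R+1}$. Testing \eqref{eq: angle} with $f=\eta\,\psi(\theta)$ gives
\begin{align}\label{eq: tested}
\int\eta\,\psi'(\theta)|H|^2\,d\nu=-\int\psi(\theta)\langle\nabla\eta,\nabla\theta\rangle\,d\nu
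+\int\Big\langle\Phi,\,\eta\,\psi'(\theta)H+\psi(\theta)\Big(i\nabla\eta-\frac\eta2\,ix\Big)\Big\rangle\,d\nu.
\end{align}
By \eqref{eq: local energy}, $\int_{B_{R+1}}|H|^2\,d\nu\le CR^4a^2$. So the left-hand side of \eqref{eq: tested} is at least the integral in the statement minus $CR^4wa^2$.

The area bound gives $\nu(B_{R+1}\smallsetminus B_R)\le CR^2e^{-R^2/4}$. By Cauchy--Schwarz, the first term on the right is at most $Cw\cdot Re^{-R^2/8}\cdot R^2a$. The second is at most $C\cG(R^2a+w)$, because $\int(1+r^2)\,d\nu\le C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: loj}-(i)]
If $a=0$, then Lemmas \ref{lem: flux} and \ref{lem: slicing} show that $\cF$ is an integer, and there is nothing more to prove. Assume that $0<a\le\min\{a_1,1/C_2\}$, and let $\Theta$ and $U$ be as in Lemma \ref{lem: localization}.

Apply Lemma \ref{lem: window} with $w=C_2a$ at each point of $\Theta$. Since $|x^\perp|^2\le8|H|^2+8|\Phi|^2$, $\cG\le a$, and $\rho\ge c$ on $B_2$, we obtain
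\begin{align*}
\int_{U\cap B_2}\big(|H|^2+|x^\perp|^2\big)\,d\mu\le C\mathcal R,\qquad
\mathcal R:=R^4a^3+R^3e^{-R^2/8}a^2+R^2a\,\cG.
\end{align*}
The good radii have measure at least $1/2$. By the coarea formula, one of them satisfies $q(\Gamma_s\cap U)\le C\mathcal R$. Fix this radius $s$.

For each essential component $\gamma$ of $\Gamma_s$, let $k_\gamma$ be an integer closest to $m(\gamma)$, and put $k:=\sum_\gamma k_\gamma$. All these components lie in $U$. Hence \eqref{eq: quantization} gives
\begin{align*}
\Big|k-\sum_{\gamma\text{ essential}}m(\gamma)\Big|\le Cq(\Gamma_s\cap U)\le C\min\{\mathcal R,a^2\}.
\end{align*}
Together with \eqref{eq: inessential} and Lemma \ref{lem: flux}, this proves $|\cF-k|\le Ca^2$.

The remaining components have nonnegative flux, so $m(s)\ge k-C\mathcal R$. The lower bound in Lemma \ref{lem: flux} then gives
\begin{align}\label{eq: before absorption}
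\cF-k\ge c_1\cD^2-C\cG^2-C_3\mathcal R,
\end{align}
where $C_3=C_3(\Lambda)$ is independent of $R$. Fix $R$ so that $C_3R^3e^{-R^2/8}\le c_1/6$. Then fix $a_0\le\min\{a_1,1/C_2\}$ so that $C_3R^4a_0\le c_1/6$. By Young's inequality, $C_3R^2a\,\cG\le c_1a^2/6+C\cG^2$. Thus, for $a\le a_0$,
\begin{align*}
C_3\mathcal R\le\frac{c_1}2\cD^2+C\cG^2.
\end{align*}
Substituting in \eqref{eq: before absorption} proves \eqref{eq: loj}. Finally, we decrease $a_0$ so that $C_0a_0^2\le1/4$.
\end{proof}

\subsection{The zero-Maslov case}
For zero-Maslov surfaces, smallness of $\cG$ forces smallness of $\cD$. Since the angle may be unbounded, we use the Sobolev inequality of Michael and Simon \cite{MS}: every compactly supported Lipschitz function $f$ on a surface immersed in Euclidean space satisfies
\begin{align}\label{eq: MS}
\Big(\int f^2\,d\mu\Big)^{1/2}\le C\int\big(|\nabla f|+|H||f|\big)\,d\mu.
\end{align}

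\begin{lemma}\label{lem: graded}
If $L_j\in\cL_\Lambda$ are zero-Maslov and $\cG(L_j)\to0$, then $\cD(L_j)\to0$.
\end{lemma}
\begin{proof}
Let $L\in\cL_\Lambda$ have real-valued angle $\theta$ and $0<\cG\le1$; the argument applies equally with $\cG$ replaced by any upper bound in $(0,1]$, which covers $\cG=0$. We have $\int|H|^2\,d\nu\le C$. For $l\in\Z$, we may therefore use $f=\max\{-1,\min\{1,\theta-l\}\}$ in \eqref{eq: angle}, after a cutoff. This gives
\begin{align}\label{eq: unit window}
\int_{\{|\theta-l|<1\}}|H|^2\,d\nu\le C\cG.
\end{align}
Fix $R\ge1$ and set
\begin{align*}
V_l:=B_R\cap\{|\theta-l|\le1/2\},\qquad W_l:=B_{R+1}\cap\{|\theta-l|<1\},\qquad b_l:=\mu(W_l).
\end{align*}
The sets $V_l$ cover $L\cap B_R$, and $\sum_lb_l\le C_R$. Apply \eqref{eq: MS} to $\eta\,(1-|\theta-l|)_+$, with $\eta$ as in Lemma \ref{lem: window}. By \eqref{eq: unit window},
\begin{align*}
\mu(V_l)\le C\Big(\int_{W_l}(1+|H|)\,d\mu\Big)^2\le C_R\,b_l(b_l+\cG).
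\end{align*}
So the sets $V_l$ with $b_l\le\cG^{1/2}$ have total area at most $C_R\cG^{1/2}$, and $|x^\perp|\le R$ on them. There are at most $C_R\cG^{-1/2}$ other indices. By \eqref{eq: unit window}, the integral of $|H|^2\,d\nu$ over the corresponding sets is at most $C_R\cG^{1/2}$, and there we use $|x^\perp|^2\le8|H|^2+8|\Phi|^2$. Outside $B_R$, the integrand of $\cD^2$ is at most $R^{-2}$. Altogether,
\begin{align*}
\cD^2\le C_R\,\cG^{1/2}+CR^{-2}.
\end{align*}
Apply this to $L_j$, and let first $j\to\infty$ and then $R\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: loj}-(ii)]
We may assume that $0<k-\cF\le1/2$. By Lemma \ref{lem: graded}, there is $g_0=g_0(\Lambda)>0$ such that $\cG\le g_0$ implies $a\le a_0$. If $\cG\le g_0$, the integer in part (i) is within $1/4$ of $\cF$. It therefore equals $k$, and \eqref{eq: loj} applies. If $\cG>g_0$, then $k-\cF\le g_0^{-2}\cG^2$. We increase $C_0$ accordingly, and decrease $a_0$ in part (i) to retain $C_0a_0^2\le1/4$.
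\end{proof}

\section{Proof of the uniqueness of blow-downs}\label{sec: unique}
We first record the elementary consequence of the inequality that we need. Suppose that $E\ge0$ is absolutely continuous on $[\sigma,\tau]$, with $E'=\cG^2$ and $E\le A\cG^2$ almost everywhere. Then
\begin{align}\label{eq: ODE}
E(\sigma)\le e^{-(\tau-\sigma)/A}E(\tau),\qquad\int_\sigma^\tau\cG\le2\sqrt{AE(\tau)}.
\end{align}
The first bound follows from $E'\ge E/A$. For the second, note that $\cG\le2\sqrt A\,(\sqrt E)'$ where $E>0$, while $\cG=0$ almost everywhere on $\{E=0\}$.

\begin{proof}[Proof of Theorem \ref{thm: main}]
The function $\cF(\tau)$ is bounded and non-increasing. Set
\begin{align*}
Q:=\lim_{\tau\to-\infty}\cF(\tau),\qquad E(\tau):=Q-\cF(\tau)=\int_{-\infty}^\tau\cG^2.
\end{align*}

We claim that $a(\sigma_j)\to0$ along some sequence $\sigma_j\to-\infty$. In case (i), take any sequence with $\cG(\sigma_j)\to0$ and apply Lemma \ref{lem: graded}. In case (ii), Lemma \ref{lem: Z} and the area bound give $\tau_j\to-\infty$ with $\cZ(\tau_j)\to0$. Choose $\sigma_j\in[\tau_j,\tau_j+1]$ with $\cG(\sigma_j)\to0$. Then $\cZ(\sigma_j)\to0$ by \eqref{eq: speed}, and $\cD(\sigma_j)\to0$ by Lemma \ref{lem: Z}. This proves the claim.

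In both cases $\cZ(\sigma_j)\to0$. By Lemma \ref{lem: compactness}, $Q$ is an integer and, along a subsequence, $\mu_{\sigma_j}$ converges to a measure $\mu_\infty$ of the form \eqref{eq: planes}.

Put $A:=\max\{C_0,4a_0^{-2}\}$. At every time with $E\le1/4$ and $\cZ\le a_0^2/2$, we have
\begin{align}\label{eq: along flow}
E\le A\cG^2,\qquad\cD^2\le C\cG^2.
\end{align}
Indeed, if $\cG\ge a_0/2$, this follows from $E\le1$ and $\cD^2\le\cF\le C$. Otherwise Lemma \ref{lem: Z} gives $a^2\le\cZ+\frac54\cG^2<a_0^2$. The integer in Theorem \ref{thm: loj}-(i) is then $Q$, and \eqref{eq: loj} gives both inequalities because $E\ge0$.

We now show that the flow remains in this regime. Fix $\tau_0$ so negative that $E(\tau_0)\le\eps$, where $\eps=\eps(\Lambda)\le1/4$ is chosen below. Take $j$ so large that $\sigma_j<\tau_0$ and $\cZ(\sigma_j)\le a_0^2/8$. Let $[\sigma_j,\tau_*]$ be the maximal subinterval of $[\sigma_j,\tau_0]$, starting at $\sigma_j$, on which $\cZ\le a_0^2/2$. By \eqref{eq: along flow}, \eqref{eq: ODE} and \eqref{eq: speed},
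\begin{align*}
\cZ(\tau_*)\le\frac{a_0^2}8+C\sqrt\eps\le\frac{a_0^2}4
\end{align*}
for a suitable $\eps$. Since $\cZ$ is continuous, $\tau_*=\tau_0$. Letting $j\to\infty$, we conclude that \eqref{eq: along flow} holds for almost every $\tau\le\tau_0$.

Set $\alpha:=1/(2A)$. By \eqref{eq: ODE} and \eqref{eq: speed}, for all $\sigma<\tau\le\tau_0$,
\begin{align*}
E(\tau)\le e^{2\alpha(\tau-\tau_0)},\qquad\dd(\nu_\sigma,\nu_\tau)\le C\sqrt{E(\tau)}\le Ce^{\alpha(\tau-\tau_0)}.
\end{align*}
Take $\sigma=\sigma_j\to-\infty$ and recall that $e^\tau=|t|^{-1}$. This proves the first estimate in \eqref{eq: rate}, and hence uniqueness. The second estimate follows from
\begin{align*}
\int\frac{|H|^2+|x^\perp|^2}{(1+r^2)^2}\,d\nu_\sigma\le3a(\sigma)^2\le C\cG(\sigma)^2,
\end{align*}
since $\int_{-\infty}^\tau\cG^2=E(\tau)$.
\end{proof}

\subsection{Limits of smooth flows}
\begin{proof}[Proof of Corollary \ref{cor: limits}]
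Write $\nu^j_\tau$, $\cF_j$ and $\cG_j$ for the quantities associated with $M^j$. Write $\nu_\tau$ for the limiting Gaussian measures and $\cF(\tau)$ for their masses. By the area bound, $\dd(\nu^j_\tau,\nu_\tau)\to0$ for every $\tau\le0$. In particular $\cF$ is bounded and non-increasing. Let $Q$ be its limit at $-\infty$.

Take $\tau_l\to-\infty$. Since $\cF(\tau_l-1)-\cF(\tau_l)\to0$, Lemma \ref{lem: flow} provides indices $j_l$ and times $\sigma_l\in[\tau_l-1,\tau_l]$ such that
\begin{align*}
\cG_{j_l}(\sigma_l)\to0,\qquad\dd(\nu^{j_l}_{\sigma_l},\nu_{\tau_l})\to0.
\end{align*}
By Lemmas \ref{lem: graded} and \ref{lem: compactness}, $Q$ is an integer, and a subsequence of $\nu_{\tau_l}$ converges to $\rho\,\mu_\infty$ with $\mu_\infty$ as in \eqref{eq: planes}.

Fix $\tau_0$ with $\cF(\tau_0)>Q-1/4$, and let $\sigma<\tau\le\tau_0$. For large $j$, Theorem \ref{thm: loj}-(ii) gives $Q-\cF_j\le A\cG_j^2$ on $[\sigma,\tau_0]$. We use \eqref{eq: ODE} on the subinterval where $\cF_j\le Q$, and Cauchy--Schwarz on the subinterval where $\cF_j>Q$. This yields
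\begin{align*}
(Q-\cF_j(\tau))_+&\le e^{2\alpha(\tau-\tau_0)},\\
\int_\sigma^\tau\cG_j&\le2\sqrt{A\,(Q-\cF_j(\tau))_+}+\sqrt{(\tau-\sigma)\,(\cF_j(\sigma)-Q)_+}.
\end{align*}
The last term tends to zero as $j\to\infty$, because $\cF(\sigma)\le Q$. Also, $\int_\sigma^\tau\cG_j^2\to\cF(\sigma)-\cF(\tau)\le Q-\cF(\tau)$. Hence \eqref{eq: speed} gives $\dd(\nu_\sigma,\nu_\tau)\le Ce^{\alpha(\tau-\tau_0)}$. Taking $\sigma=\tau_l\to-\infty$ completes the proof.
\end{proof}

\subsection{Examples}
\begin{example}[The rate]\label{ex: rate}
Let $(z,w)$ be unitary linear coordinates for the complex structure $J_0$, and let $Q\ge2$. The smooth curve
\begin{align*}
M:=\{w^Q=z^{Q-1}+1\}
\end{align*}
is special Lagrangian and has quadratic area growth. It defines a static ancient flow whose blow-down is the plane $\{w=0\}$ with multiplicity $Q$. On the part of $|t|^{-1/2}M$ where $1\le|z|\le2$, the height $|w|$ is comparable to $|t|^{-1/(2Q)}$. Testing with smooth approximations of $\min\{1,|w|\}$ gives
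\begin{align*}
\dd(\nu_\tau,\rho\,\mu_\infty)\ge c|t|^{-1/(2Q)}.
\end{align*}
Thus the power rate in Theorem \ref{thm: main} cannot be replaced by a faster one, and necessarily $\alpha(\Lambda)\to0$ as $\Lambda\to\infty$.
\end{example}

\begin{example}[Non-static flows]
The product of the grim reaper with a line is a zero-Maslov translator whose blow-down is a double plane. The blow-downs of the two-dimensional translators of Joyce, Lee and Tsui \cite{JLT} are pairs of planes meeting along a line. Higher multiplicity and non-transverse intersections therefore both occur among the non-static flows covered by Theorem \ref{thm: main}.
\end{example}

\end{document}
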